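\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\title[Flips of regular fourfolds]{Flips of regular fourfolds in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\MA}{\mathcal{A}}
\newcommand{\MV}{\mathcal{V}}
\newcommand{\MY}{\mathcal{Y}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\red}{\mathrm{red}}
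\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\begin{abstract}
Let $X$ be a regular four-dimensional scheme of positive or mixed characteristic whose closed points have perfect residue fields. We show that every flipping contraction of $X$ contracts finitely many disjoint planes with normal bundle $\MO(-1)^{\oplus 2}$, and that its flip exists and is regular. For a smooth projective fourfold in any positive characteristic, it follows that every small $K_X$-negative extremal ray can be contracted and flipped.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Smooth threefolds have no flips \cite{Mor82}, \cite{Kol91}, so flips of smooth varieties first appear in dimension four. Over the complex numbers, Kawamata proved that every flip of a smooth fourfold replaces disjoint planes by lines \cite{Kaw89}. Our main result extends his theorem to positive and mixed characteristic.

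\begin{thm}[Subsection \ref{ss-flip}]\label{main-flip}
Let $Z$ be a normal integral excellent scheme with a dualising complex. Assume that, for every closed point $z \in Z$, the ring $\MO_{Z,z}$ has dimension four and $\kappa(z)$ is a perfect field of positive characteristic. Let $f : X \to Z$ be a flipping contraction with $X$ regular.
\begin{enumerate}
\item The set $f(\Ex(f))$ consists of finitely many closed points. The scheme-theoretic fibre over such a point $z$ is $\P^2_{\kappa(z)}$, with normal bundle $\MO(-1)^{\oplus 2}$.
\item The flip $X^+ \to Z$ exists and $X^+$ is regular. Each plane is replaced by a line $\P^1_{\kappa(z)}$ with normal bundle $\MO(-1)^{\oplus 3}$. The blowup of $X$ along the planes is also the blowup of $X^+$ along the lines.
\end{enumerate}
\end{thm}

For example, $Z$ can be a normal fourfold over a perfect field of characteristic $p>0$, or a normal four-dimensional integral scheme of finite type over $\mathbb Z$. We need no lower bound on $p$ and no resolution of singularities in dimension greater than two. Imperfect residue fields at closed points are not treated.

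For smooth projective fourfolds, the existence of the contraction need not be assumed.

\begin{thm}[Subsection \ref{ss-ray}]\label{main-ray}
Let $X$ be a smooth projective fourfold over an algebraically closed field of characteristic $p>0$. Let $\mathcal R$ be a $K_X$-negative extremal ray which is small, i.e., its curves cover no divisor. Then these curves sweep out a disjoint union of planes with normal bundle $\MO(-1)^{\oplus 2}$, the ray $\mathcal R$ has a contraction onto a projective variety, and the flip is a smooth projective fourfold. Every sequence of such flips starting from $X$ has length less than the fourth Betti number $b_4(X)$.
\end{thm}

\begin{cor}\label{main-cor}
Let $X$ be as in Theorem \ref{main-ray}. If $|mK_X|$ is nonempty and has no fixed divisor for some $m>0$, then finitely many flips lead from $X$ to a smooth projective fourfold with nef canonical divisor.
\end{cor}

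The starting point of this work is Tanaka's theorem that flops of smooth threefolds in positive characteristic are smooth \cite{Tan23}. For flops, this fails in dimension four even over $\mathbb C$ (see, e.g., \cite{FS26}). By Theorem \ref{main-flip}, it holds for flips. In characteristic zero, Kawamata's work was extended to certain singular fourfolds by Kachi \cite{Kac95}, \cite{Kac96} and Takagi \cite{Tak99}. In residue characteristic $p>5$, Hacon--Witaszek \cite{HW23} and Xie--Xue \cite{XX} established special cases of the four-dimensional minimal model program, and Waldron \cite{Wal26} proved a cone theorem for effective pairs, assuming the existence of log resolutions. These papers do not describe the flipping locus of a regular fourfold.

Like Kawamata, we use members of $|-K_X|$ to relate the flipping locus to flopping curves on threefolds. In characteristic zero, such members are produced by the Kawamata--Viehweg vanishing theorem. This is unavailable here, and even smooth Fano fourfolds can violate Kodaira vanishing \cite{WW26}. The main new ingredient is the following result.

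\begin{thm}[Theorem \ref{t-bpf}]\label{main-bpf}
In the situation of Theorem \ref{main-flip}, the divisor $-K_X$ is $f$-free.
\end{thm}

\subsection{Overview of the proofs}

We may assume that $Z$ is the spectrum of a complete local ring with algebraically closed residue field. Let $F$ be the closed fibre and set $L := \omega_X^{-1}$. The proof has four parts.
\begin{enumerate}
\item[(I)] The normalisation of $F_{\red}$ is a disjoint union of planes.
\item[(II)] The normalisation map is bijective.
\item[(III)] $L$ is globally generated and $F_{\red} \simeq \P^2$.
\item[(IV)] The normal bundle of this plane is $\MO(-1)^{\oplus 2}$.
\end{enumerate}

(I) This follows from Mori's bend-and-break. In mixed characteristic, $X$ can fail to be smooth over the coefficient ring at every point of $F$ (Example \ref{e-mixed}). In Section \ref{s-deform}, we therefore derive the necessary dimension estimates from regularity alone.

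(II) Vanishing in top degree gives $H^2(F_{\red}, L^{-1})=0$. This forces the normalisation to be injective in codimension one, except that it might identify two lines. Such an identification would contradict the fact that the space of lines is Cohen--Macaulay. An identification of two isolated points would produce a nodal conic with too few deformations.

(III) By (II), linear forms on $\P^2$ extend to $X$ after raising them to a power of $p$. Their roots are sections of $L$ on the absolute integral closure of $X$. Applying Bhatt's vanishing theorem to their Koszul complex, we show that $L$ is generated at the normal points of $F_{\red}$. In particular, some section of $L$ is nonzero on $F_{\red}$. Its zero locus is automatically a regular threefold, and this allows us to remove the remaining base points.

(IV) On each line, the normal bundle has type $(-1,-1)$, $(0,-2)$, or $(1,-3)$. Using the Hilbert schemes of lines and of double lines, we show that the type is the same for all lines. In positive characteristic, this still leaves room for twists of Frobenius pullbacks of $T_{\P^2}$. For these bundles, $Z$ would have too few functions to be four-dimensional.

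\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item Excellent schemes are noetherian.
\item A {\em flipping contraction} is a projective birational morphism $f : X \to Z$ of normal integral schemes such that the exceptional locus $\Ex(f)$ is nonempty of codimension at least two and $-K_X$ is $f$-ample. We impose no condition on the relative Picard number. Its {\em flip} is a projective birational morphism $X^+ \to Z$ from a normal integral scheme such that no divisor is contracted and $K_{X^+}$ is $\mathbb Q$-Cartier and ample over $Z$.
\item A {\em rational curve} over an algebraically closed field is an integral proper curve with normalisation $\P^1$.
\item $N_{Y/X}$ denotes the normal bundle of a regular immersion $Y \hookrightarrow X$.
\item For a domain $A$, we write $A^+$ for its integral closure in an algebraic closure of its fraction field. For an integral scheme $Y$, the corresponding quasi-coherent $\MO_Y$-algebra is denoted by $\MA_Y$.
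\end{enumerate}

\subsection{Vanishing theorems}

We use two deep results. The first is the direct summand theorem \cite{And18}: every finite extension of a regular ring splits as a map of modules. The second is the following theorem, which is due to Bhatt \cite{Bha20} in mixed characteristic and goes back to Hochster--Huneke \cite{HH92} in characteristic $p$.

\begin{thm}[{\cite[Proposition 3.6]{BMP23}}]\label{t-Bhatt}
Let $T$ be an excellent local domain of residue characteristic $p>0$. Let $Y \to \Spec T$ be a proper surjective morphism from an integral scheme, with closed fibre $F$. If $H$ is a big and semi-ample invertible sheaf on $Y$, then
\[
H^j_F(Y, H^{-1} \otimes \MA_Y)=0 \qquad \text{for } j < \dim Y.
\]
\end{thm}

In all our applications, $Y \to \Spec T$ is generically finite. Every invertible sheaf is then big, and $H = \MO_Y$ is allowed. The case $Y = \Spec T$ says that the local cohomology of $T^+$ vanishes in degrees below $\dim T$.

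When $T$ is complete, Grothendieck duality and local duality identify $H^j_F(Y, H^{-1})$ with the Matlis dual of $H^{-j}(Y, \omega_Y^{\bullet} \otimes H)$ for every invertible sheaf $H$. Over a field, the next statement is proved by means of Frobenius in \cite[Subsection 6.3]{Tan23}. We replace Frobenius by arbitrary finite covers.

\begin{prop}\label{p-top}
Let $T$ be a complete noetherian local domain of residue characteristic $p>0$. Let $Y \to \Spec T$ be a projective, surjective, generically finite morphism from a regular integral scheme. Assume that the closed fibre $F$ has dimension $r \geq 1$. Then $H^r(W, \omega_Y|_W)=0$ for every closed subscheme $W \subset Y$.
\end{prop}

\begin{proof}
The functor $H^{r+1}(Y,-)$ vanishes on coherent sheaves, so we may assume $W=Y$. Set $c := \dim Y - r$. Let $\pi : Y' \to Y$ be a finite surjective morphism from a normal integral scheme. By the direct summand theorem, the trace $\pi_*\omega_{Y'} \to \omega_Y$ is surjective. Hence so is $H^r(Y', \omega_{Y'}) \to H^r(Y, \omega_Y)$. This map factors through $H^{-c}(Y', \omega^{\bullet}_{Y'})$. By duality, $H^c_F(Y, \MO_Y) \to H^c_F(Y, \pi_*\MO_{Y'})$ is injective. Passing to the colimit over $Y'$, we get
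\[
H^c_F(Y, \MO_Y) \hookrightarrow H^c_F(Y, \MA_Y)=0
\]
by Theorem \ref{t-Bhatt}. Dualising again gives $H^r(Y, \omega_Y)=0$.
\end{proof}

\subsection{The local setting}

The following notation is in force from here until the end of the proof of Theorem \ref{t-local-flip}.

\begin{nota}\label{n-local}
Let $(R, \m, k)$ be a four-dimensional complete noetherian normal local domain, where $k$ is algebraically closed of characteristic $p>0$. Let $f : X \to \Spec R$ be a flipping contraction with $X$ regular. Set $L := \omega_X^{-1}$. Degrees of curves are taken with respect to $L$. The closed fibre $F$ is connected and has dimension one or two. Let $\nu : \widetilde F \to F_{\red}$ be the normalisation.

Fix a surjection $S \to R$ from a complete regular local ring $(S, \m_S, k)$ of dimension $d$, and a closed immersion $X \subset P := \P^n_S$. Set $P_k := \P^n_k$ and $\MV := N_{X/P}$. We have
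\begin{equation}\label{e-adj}
\operatorname{rank} \MV = d+n-4, \qquad L \simeq \MO_X(n+1) \otimes (\det \MV)^{-1}.
\end{equation}
An irreducible scheme or algebraic space over $S$ is {\em vertical} if it maps to the closed point, and {\em horizontal} otherwise.
\end{nota}

\begin{rem}\label{r-horizontal}
Suppose that the fibre over a prime $\fp \neq \m$ has positive dimension. Since $\dim \Ex(f) \leq 2$, both this fibre and $R/\fp$ have dimension one. In particular, the geometric fibre contains only finitely many integral curves. Consequently, a horizontal irreducible parameter space for pairwise distinct integral curves in the geometric fibres of $f$ has dimension at most one.
\end{rem}

\begin{ex}\label{e-mixed}
Let $\mathcal X$ be the total space of $\MO(-1)^{\oplus 2}$ over $\P^2_{W(k)}$. Let $h \neq 0$ be a function on $\mathcal X$ vanishing to order at least two along the zero section. The divisor $\{p=h\}$ meets the zero section in $\P^2_k$. It is regular along this plane, with normal bundle $\MO(-1)^{\oplus 2}$, but it is not smooth over $W(k)$ at any point of the plane.
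\end{ex}

\section{Deformations inside a regular scheme}\label{s-deform}

In this section, we prove the dimension estimates for families of curves and planes in $X$. They are classical when $X$ is smooth over a field \cite[Chapters I and II]{Kol96}. We deform inside $P$ and count the equations needed to stay in $X$.

\subsection{Counting equations}

\begin{lem}\label{l-equations}
Let $(B, \m_B, k)$ be a noetherian local $S$-algebra and let $\MY \to \Spec B$ be flat and projective, with closed fibre $Y$. Let $G : \MY \to P$ be an $S$-morphism whose restriction $g$ to $Y$ factors through $X$. Let $\fa \subset B$ be the smallest ideal modulo which $G$ factors through $X$. Then $\fa$ is generated by at most $h^0(Y, g^*\MV)$ elements.
\end{lem}

\begin{proof}
The ideal $\fa$ exists by \cite[7.7.8]{EGA3}. Let $I_X \subset \MO_P$ be the ideal of $X$. By flatness, we have a homomorphism
\[
G^*I_X \to \fa\MO_{\MY} \to (\fa/\m_B\fa) \otimes_k \MO_Y.
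\]
It induces a linear map $(\fa/\m_B\fa)^{\vee} \to \Hom(G^*I_X, \MO_Y) = H^0(Y, g^*\MV)$. If $\lambda$ lies in the kernel, then $G$ factors through $X$ modulo the ideal $\Ker(\lambda : \fa \to k)$. The minimality of $\fa$ gives $\lambda=0$. We conclude by Nakayama's lemma.
\end{proof}

If a closed subscheme $Y \subset F$ is a local complete intersection scheme, then it is regularly immersed in each of $X$, $P$, and $P_k$. Hence there are exact sequences
\begin{gather}
0 \to N_{Y/X} \to N_{Y/P} \to \MV|_Y \to 0, \label{e-N1}\\
0 \to N_{Y/P_k} \to N_{Y/P} \to (\m_S/\m_S^2)^{\vee} \otimes_k \MO_Y \to 0. \label{e-N2}
\end{gather}

\subsection{Morphisms from curves}

Stable maps of genus zero and fixed degree to the fibres of $X \to \Spec S$ form a proper algebraic stack over $S$ \cite{AO01}. Let $M$ be the open locus, taken over all degrees, of maps which are birational onto their images. Such maps have trivial automorphism group schemes, so $M$ is an algebraic space. Let $M_1 \subset M$ be the part of degree one. It contains every stable map of degree one, and hence is proper over $S$.

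\begin{prop}\label{p-maps}
Let $g : C \to F$ be a morphism from a curve over $k$ which is either smooth, connected and projective, or a nodal conic.
\begin{enumerate}
\item If $C$ is smooth, then $\dim_{[g]} \Hom_k(C,F) \geq \deg g^*L - c$, where $c$ depends only on $d$, $n$, and the genus of $C$.
\item If $[g] \in M$, then the complete local ring of $M$ at $[g]$ is the quotient of a regular local ring of dimension $a$ by $b$ elements, where $a-b = \deg g^*L+1$.
\end{enumerate}
\end{prop}

\begin{proof}
Embed $C$ in $\P^3_k$ and apply (\ref{e-N1}) and (\ref{e-N2}) to the graph of $g$ in $\P^3_X \subset \P^3_P$. We see that $g^*\MV$ is a quotient of an extension of $\MO_C^{\oplus d}$ by $N_{C/P_k \times \P^3_k}$. The latter bundle has rank $n+2$ and is generically generated by global sections. Therefore
\[
h^1(C, g^*\MV) \leq (d+n+2)\, h^1(C, \MO_C).
\]

The scheme $\Hom_k(C,P_k)$ has dimension at least $\chi(g^*T_{P_k})$ at $[g]$. By Lemma \ref{l-equations},
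\[
\dim_{[g]} \Hom_k(C,F) \geq \chi(g^*T_{P_k}) - \chi(g^*\MV) - h^1(g^*\MV).
\]
Now (1) follows from (\ref{e-adj}) and the Riemann--Roch theorem.

For (2), set $e := \deg g^*\MO_P(1)$. The space of stable maps to $P$ is smooth over $S$, so it is regular of dimension $a = d+(n+1)e+n-3$ at $[g]$. By Lemma \ref{l-equations}, $M$ is cut out by
\[
b = h^0(g^*\MV) = \chi(g^*\MV) = (n+1)e - \deg g^*L + d+n-4
\]
equations.
\end{proof}

\begin{cor}\label{c-no-lines}
No geometric fibre of $f$ over a prime $\fp \neq \m$ contains a rational curve of degree one.
\end{cor}

\begin{proof}
Otherwise $M_1$ has a horizontal irreducible component. By Remark \ref{r-horizontal}, its dimension is at most one. By properness it contains a closed point over $\m$, where its dimension is at least two by Proposition \ref{p-maps}(2).
\end{proof}

\subsection{Hilbert schemes}

\begin{prop}\label{p-Hilb}
Let $Y \subset F$ be a closed subscheme isomorphic to $\P^1_k$, to $\P^2_k$, or to a double line in $\P^2_k$. Set $h^i := h^i(Y, N_{Y/X})$. Then the local ring of $\Hilb(X/S)$ at $[Y]$ has embedding dimension $h^0$ and dimension at least $h^0-h^1$. If its dimension equals $h^0-h^1$, then it is a complete intersection.
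\end{prop}

\begin{proof}
We have $H^0(\MO_Y)=k$ and $H^i(\MO_Y)=0$ for $i>0$. The Euler sequence gives $H^1(T_{P_k}|_Y)=0$. We claim that $H^1(N_{Y/P_k})=0$. For smooth $Y$, this follows from $H^2(T_Y)=0$. For the double line, the cokernel of $T_{P_k}|_Y \to N_{Y/P_k}$ is $\mathcal{E}xt^1(\Omega_Y, \MO_Y)$. This sheaf is also a quotient of the normal bundle of $Y$ in a plane, so its $H^1$ vanishes, and the claim follows.

Thus $\Hilb(P/S)$ is smooth over $S$ at $[Y]$. Let $B$ be its local ring there, $\MY$ the universal family, and $\fa$ the ideal of $\Hilb(X/S)$. By (\ref{e-N2}), we have $H^1(N_{Y/P})=0$ and $\dim B = h^0(N_{Y/P})$. By Lemma \ref{l-equations} and (\ref{e-N1}), the ideal $\fa$ is generated by at most
\[
h^0(\MV|_Y) = \dim B - (h^0-h^1)
\]
elements. Only the embedding dimension remains to be computed.

The ideal $I_Y \subset \MO_P$ maps into $\m_B\MO_{\MY}$, and hence to $(\m_B/\m_B^2) \otimes_k \MO_Y$. This defines
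\[
\theta : (\m_B/\m_B^2)^{\vee} \to H^0(N_{Y/P}).
\]
On the functionals killing $\m_S$, the map $\theta$ is the usual isomorphism onto $H^0(N_{Y/P_k})$. On the quotient $(\m_S/\m_S^2)^{\vee}$, it induces the identity. So $\theta$ is bijective. A functional $\lambda$ kills $\fa$ if and only if $I_X$ maps into $\Ker(\lambda : \m_B \to k) \cdot \MO_{\MY}$. This means that $\theta(\lambda)$ kills $I_X$, that is, $\theta(\lambda) \in H^0(N_{Y/X})$. Hence $B/\fa$ has embedding dimension $h^0$.
\end{proof}

\section{The closed fibre}

The goal of this section is Theorem \ref{t-bpf}, which says that $F_{\red}$ is a plane and $L$ is globally generated.

\subsection{Normalisation}

\begin{prop}\label{p-planes}
Every connected component of $\widetilde F$ is isomorphic to $\P^2_k$, and $\nu^*L$ restricts to $\MO(1)$ on it.
\end{prop}

\begin{proof}
Let $E$ be an irreducible component of $F_{\red}$. Let $E^{\circ} \subset E$ be the complement of the other components. Take a nonconstant morphism from a smooth projective curve to $E$ whose image contains a point $x \in E^{\circ}$. Composing with powers of Frobenius increases the degree without changing the genus. By Proposition \ref{p-maps}(1) and bend-and-break \cite[Proposition 3.1]{Deb01}, there is a rational curve in $F$ through $x$. It necessarily lies in $E$.

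Choose a rational curve meeting $E^{\circ}$ of the smallest possible degree $\delta$. By Proposition \ref{p-maps}(2), its normalisation lies on an irreducible component of $M$ of dimension at least $\delta+1 \geq 2$. This component is vertical by Remark \ref{r-horizontal}. Its general members meet $E^{\circ}$, so they lie in $E$. In particular, $E$ is a surface. If $\delta \geq 2$, then two general points of a general member lie on a positive-dimensional family of members. Bend-and-break \cite[Proposition 3.2]{Deb01} then yields a rational curve of smaller degree meeting $E^{\circ}$. Hence $\delta=1$.

Let $E' \to E$ be a resolution, and let $L'$ be the pullback of $L$. The proper transforms $C \subset E'$ of the general members form an algebraic family of dimension at least two. Infinitely many of them pass through a general point. Therefore $C^2 \geq 1$, and two general points of $E'$ are joined by a rational curve. As $L' \cdot C=1$ and $L'^2 \geq 1$, the Hodge index theorem gives $C^2=1$ and $C \equiv L'$.

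The Albanese variety of $E'$ is trivial, so the curves $C$ are linearly equivalent and $h^0(E', \MO(C)) \geq 3$. The restriction of this linear system to the normalisation $\P^1$ of $C$ is therefore the complete system $|\MO(1)|$. Thus $|C|$ is base point free of dimension two. It defines a birational morphism $E' \to \P^2_k$ which contracts exactly the $L'$-trivial curves. Hence $\P^2_k$ is the normalisation of $E$, and $L$ pulls back to $\MO(1)$.
\end{proof}

From now on, a {\em line} in $\widetilde F$ means a line in one of these planes.

\subsection{Bijectivity}

\begin{prop}\label{p-bij}
The normalisation $\nu : \widetilde F \to F_{\red}$ is bijective. In particular, $\widetilde F \simeq \P^2_k$.
\end{prop}

\setcounter{step}{0}
\begin{proof}
Let $\Gamma \subset F$ be an integral curve, and let $B_1, \dots, B_m \subset \widetilde F$ be the integral curves lying over it.

\begin{step}\label{s1-bij}
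Each $B_j \to \Gamma$ is birational. If $m \geq 2$, then all the $B_j$ are lines.
\end{step}

\begin{proof}[Proof of Step \ref{s1-bij}]
Set $Q := \nu_*\MO_{\widetilde F}/\MO_{F_{\red}}$. We have $H^1(\widetilde F, \nu^*L^{-1})=0$ by Proposition \ref{p-planes}, and $H^2(F_{\red}, L^{-1})=0$ by Proposition \ref{p-top}. Hence $H^1(Q \otimes L^{-1})=0$.

Let $\pi_j : B'_j \to \Gamma'$ be the induced maps of normalisations, and set
\[
Q_{\Gamma} := \Big(\bigoplus_{j=1}^m \pi_{j*}\MO_{B'_j}\Big)\Big/\MO_{\Gamma'}.
\]
There is a natural map from $Q$ to the direct image of $Q_{\Gamma}$, and it is surjective at the generic point of $\Gamma$. Since the support of $Q$ has dimension at most one, we get
\begin{equation}\label{e-QG}
H^1(\Gamma', Q_{\Gamma} \otimes L^{-1})=0.
\end{equation}
The sheaf $\pi_{j*}\MO_{B'_j}/\MO_{\Gamma'}$ is a quotient of $Q_{\Gamma}$. Thus
\[
0 \leq \chi\big((\pi_{j*}\MO_{B'_j}/\MO_{\Gamma'}) \otimes L^{-1}\big) = g(\Gamma') - g(B'_j) - (\deg \pi_j-1)\deg \Gamma.
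\]
The inequality $g(B'_j) \geq g(\Gamma')$ holds whether or not $\pi_j$ is separable, so $\deg \pi_j=1$. It follows that $Q_{\Gamma} \simeq \MO_{\Gamma'}^{\oplus (m-1)}$. If $m \geq 2$, then (\ref{e-QG}) gives $H^1(\Gamma', L^{-1})=0$. This forces $\deg \Gamma=1$, so each $B_j$ is a line.
\end{proof}

\begin{step}\label{s2-bij}
We have $m=1$. Consequently, only finitely many points of $F$ have more than one preimage under $\nu$.
\end{step}

\begin{proof}[Proof of Step \ref{s2-bij}]
Let $\widetilde F^{\vee}$ be the disjoint union of the dual planes. Composition with $\nu$ defines a finite morphism $\pi : \widetilde F^{\vee} \to M_1$. It is surjective by Step \ref{s1-bij} and Corollary \ref{c-no-lines}. So $M_1$ has dimension two, and it is Cohen--Macaulay by Proposition \ref{p-maps}(2). Moreover, $\pi$ is universally injective away from the finitely many lines mapping into the non-normal locus of $F_{\red}$.

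Suppose that $m \geq 2$. By Step \ref{s1-bij}, $\Gamma$ defines a point of $M_1$ with $m$ preimages. The pullback of $\widetilde F^{\vee}$ to the henselisation of $M_1$ at this point is a disjoint union of $m$ two-dimensional local schemes. Over the punctured spectrum of the henselisation, $\pi$ is a homeomorphism. Hence this punctured spectrum is disconnected. This is impossible for a local ring of depth two \cite{Har62}.
\end{proof}

\begin{step}\label{s3-bij}
The map $\nu$ is injective.
\end{step}

\begin{proof}[Proof of Step \ref{s3-bij}]
Suppose that $\nu(x_1)=\nu(x_2)$ for distinct closed points $x_1, x_2 \in \widetilde F$. Take general lines $\ell_i \ni x_i$, and glue $x_1$ to $x_2$ in their disjoint union. We obtain a stable map $g$ of degree two from a nodal conic. By Proposition \ref{p-maps}(2), there is an irreducible component $M' \ni [g]$ of $M$ of dimension at least three. If $M'$ were horizontal, then its generic member would have irreducible domain by Corollary \ref{c-no-lines}, contrary to Remark \ref{r-horizontal}. So $M'$ is vertical.

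Assume that the general member of $M'$ has smooth domain. Then $g$ extends to a family $\mathcal C \to F_{\red}$ over a smooth curve, with smooth general fibre. The surface $\mathcal C$ is normal, and its image meets the normal locus of $F_{\red}$. Hence the map lifts to $\widetilde F$. On each $\ell_i$ the lift is the inclusion, so it sends the node both to $x_1$ and to $x_2$. This is a contradiction.

Thus every member of $M'$ is given by two pointed lines $(\ell'_1, x'_1)$ and $(\ell'_2, x'_2)$ with $\nu(x'_1)=\nu(x'_2)$. By Step \ref{s2-bij}, these data are unique up to order. The data with $x'_1=x'_2$ form a proper variety, so they define a closed subset of $M$ not containing $[g]$. There are only finitely many possible pairs with $x'_1 \neq x'_2$, so the remaining data form a set of dimension two. This contradicts $\dim M' \geq 3$.
\end{proof}

Since $F$ is connected, $\widetilde F$ consists of a single plane.
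\end{proof}

\subsection{Base point freeness}

Let $\m^+ := \sqrt{\m R^+}$.

\begin{lem}\label{l-radical}
Let $A$ be the local ring of $X$ at a closed point. Then $\sqrt{\m A^+} = \m^+A^+$.
\end{lem}

\begin{proof}
It suffices to show that $y^p \in \m^+A^+$ implies $y \in \m^+A^+$. Write $y^p = \sum_i r_ib_i$ with $r_i \in \m^+$ and $b_i \in A^+$. Set $y' := \sum_i r_i^{1/p}b_i^{1/p} \in \m^+A^+$. Then $(y-y')^p \in pA^+$. Hence $y-y' \in p^{1/p}A^+ \subset \m^+A^+$.
\end{proof}

Related uses of the absolute integral closure to generate adjoint bundles appear in \cite{BMP23} and \cite{HLS24}. In the next proof we have only two sections, which do not cut out a point of $X$. We compensate by multiplying the socle class by a suitable element of $R^+$.

\begin{prop}\label{p-key}
Let $x \in F$ be a closed point over which $\nu$ is an isomorphism. Then some section of $L$ on $X$ does not vanish at $x$.
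\end{prop}

\setcounter{step}{0}
\begin{proof}
Let $(A, \n)$ be the local ring $\MO_{X,x}$, and set $\MA := \MA_X$. Fix a trivialisation of $L$ near $x$.

\begin{step}\label{s1-key}
There exist $u, v \in H^0(X, L \otimes \MA)$ which generate $L \otimes \MA$ along $F \setminus \{x\}$, and a finitely generated ideal $\fb \subset \m^+$ of $R^+$, such that $u, v \in \n A^+ + \fb A^+$.
\end{step}

\begin{proof}[Proof of Step \ref{s1-key}]
Let $u_0, v_0$ be linear forms on $\widetilde F = \P^2_k$ defining the point $\nu^{-1}(x)$. By Proposition \ref{p-bij}, $\nu$ is a finite universal homeomorphism of schemes of characteristic $p$. So $u_0^q$ and $v_0^q$ descend to $F_{\red}$ when $q$ is a large power of $p$. After enlarging $q$, they lift to $U, V \in H^0(X, L^q)$ by Serre vanishing. Let $u, v \in H^0(X, L \otimes \MA)$ be $q$-th roots of $U$ and $V$. The only common zero of $U$ and $V$ on $F$ is $x$, which gives the first assertion.

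Since $\nu$ is an isomorphism over $x$, the germ of $u_0$ is the image of some $a \in \n$. Then $U-a^q \in \sqrt{\m A}$. We also have $(u-a)^q \equiv U-a^q$ modulo $pA^+$, and $p \in \m$. Hence $u-a \in \sqrt{\m A^+} = \m^+A^+$ by Lemma \ref{l-radical}. The same argument applies to $v$. Only finitely many elements of $\m^+$ occur in the resulting expressions, and we let $\fb$ be the ideal they generate.
\end{proof}

Let $\eta \in H^4_{\n}(A) \simeq H^4_x(X, L^{-2})$ be a nonzero element killed by $\n$.

\begin{step}\label{s2-key}
The image of $\eta$ in $H^4_F(X, L^{-2})$ is nonzero.
\end{step}

\begin{proof}[Proof of Step \ref{s2-key}]
The image $\eta^+ \in H^4_{\n}(A^+)$ of $\eta$ is nonzero by the direct summand theorem. A power of $\fb$ lies in $\m R^+$, and so kills $\eta^+$. Hence there is $h \in R^+$ such that $h\eta^+ \neq 0$ and $\fb h\eta^+=0$. By Step \ref{s1-key}, both $u$ and $v$ kill $h\eta^+$.

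Consider the Koszul complex of $(u,v)$, placed in degrees $0$, $1$, and $2$:
\[
\mathcal K := \big[\, L^{-2} \otimes \MA \to (L^{-1} \otimes \MA)^{\oplus 2} \to \MA \,\big].
\]
It is exact in a neighbourhood of $F \setminus \{x\}$, so $H^4_x(X, \mathcal K) \to H^4_F(X, \mathcal K)$ is an isomorphism. Theorem \ref{t-Bhatt}, applied to $\Spec A$ and to $X \to \Spec R$, gives
\[
H^j_x(X, \mathcal K^i) = H^j_F(X, \mathcal K^i)=0 \qquad \text{for } j<4 \text{ and all } i.
\]
By the hypercohomology spectral sequences, the above isomorphism is therefore the natural map
\[
\Ker\big(H^4_x(X,\mathcal K^0) \to H^4_x(X,\mathcal K^1)\big) \xrightarrow{\ \simeq\ } \Ker\big(H^4_F(X,\mathcal K^0) \to H^4_F(X,\mathcal K^1)\big).
\]
The left side contains $h\eta^+ \neq 0$. So $h\eta^+$ has nonzero image in $H^4_F(X, L^{-2} \otimes \MA)$. By $R^+$-linearity, so does $\eta^+$. This proves the assertion.
\end{proof}

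By duality, $H^4_F(X, L^{-2})$ is the Matlis dual of $H^0(X, \omega_X \otimes L^2) = H^0(X,L)$. Step \ref{s2-key} therefore provides $s \in H^0(X,L)$ such that $s\eta$ is nonzero in $H^4_F(X, \omega_X)$. Since $\n\eta=0$, the section $s$ does not vanish at $x$.
\end{proof}

\begin{lem}\label{l-D}
Let $s \in H^0(X,L)$ be a section with $\nu^*s \neq 0$. Let $D \subset X$ be its zero scheme, and let $\ell \subset \P^2_k$ be the line defined by $\nu^*s$.
\begin{enumerate}
\item $D$ is regular, and $H^1(W, \MO_W)=0$ for every closed subscheme $W \subset D$.
\item $\nu$ is an isomorphism over a neighbourhood of $\nu(\ell)$.
\end{enumerate}
\end{lem}

\begin{proof}
The closed fibre of $D$ is supported on $\Gamma := \nu(\ell)$. Let $y \in \Gamma$ be a closed point, with maximal ideal $\n_y \subset \MO_{X,y}$. Since $\nu^*s$ vanishes to order one at every point of $\ell$, we have $s \notin \n_y^2$. Thus $D$ is regular at all of its closed points, and hence regular. It is connected because its closed fibre is. So $D$ is integral of dimension three and is not contained in $\Ex(f)$. By adjunction, $\omega_D \simeq \MO_D$. Applying Proposition \ref{p-top} to $D \to f(D)$, we obtain (1).

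In particular, $H^1(\Gamma, \MO_{\Gamma})=0$. Hence $\Gamma \simeq \P^1_k$, and the birational morphism $\ell \to \Gamma$ is an isomorphism. At the point $\nu^{-1}(y)$, the ideal $\n_y\MO_{\P^2}$ contains an equation of $\ell$ and restricts to the maximal ideal on $\ell$. So the scheme-theoretic fibre of $\nu$ over $y$ is a single reduced point. By Nakayama's lemma, $\nu$ is a closed immersion over a neighbourhood of $y$. This gives (2), because $\nu$ is surjective and its target is reduced.
\end{proof}

\begin{thm}\label{t-bpf}
The invertible sheaf $L$ is globally generated, and $(F_{\red}, L|_{F_{\red}}) \simeq (\P^2_k, \MO(1))$.
\end{thm}

\begin{proof}
By Proposition \ref{p-key}, there is a section $s$ with $\nu^*s \neq 0$. It generates $L$ along $F \setminus \nu(\ell)$, where $\ell$ is as in Lemma \ref{l-D}. At the points of $\nu(\ell)$, Lemma \ref{l-D}(2) allows us to apply Proposition \ref{p-key} again. So $L$ is generated at every closed point of $X$, and hence everywhere.

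The image of $H^0(X,L) \to H^0(\P^2_k, \MO(1))$ has no base point, so this map is surjective. Lifts of a basis define a morphism $F_{\red} \to \P^2_k$ which is a left inverse of $\nu$. Therefore $\nu$ is an isomorphism.
\end{proof}

\section{The normal bundle}

Set $E := F_{\red} \simeq \P^2_k$ and $N := N_{E/X}$, and let $E^{\vee}$ be the dual plane. In this section, we prove that $N \simeq \MO(-1)^{\oplus 2}$.

\subsection{Splitting types}

\begin{lem}\label{l-types}
For every line $\ell \subset E$, there is $a(\ell) \in \{-1,0,1\}$ such that
\[
N|_{\ell} \simeq \MO(a(\ell)) \oplus \MO(-2-a(\ell)).
\]
Moreover, $N_{\ell/X} \simeq \MO(1) \oplus N|_{\ell}$.
\end{lem}

\begin{proof}
Adjunction gives $\det N \simeq \MO(-2)$. By Theorem \ref{t-bpf} and Lemma \ref{l-D}, there is a regular divisor $D \in |L|$ with $D \cap E = \ell$ as schemes. Hence $N_{\ell/D} \simeq N|_{\ell}$ and $N_{\ell/X} \simeq N_{\ell/E} \oplus N_{\ell/D}$. Let $I \subset \MO_D$ be the ideal of $\ell$. The map $H^0(\MO_D/I^2) \to H^0(\MO_{\ell})=k$ is surjective, and $H^1(\MO_D/I^2)=0$ by Lemma \ref{l-D}(1). Thus $H^1(N^{\vee}|_{\ell})=0$, which means that each summand of $N|_{\ell}$ has degree at most one.
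\end{proof}

\begin{prop}\label{p-balanced}
If $a(\ell)=-1$ for some line $\ell$, then $N \simeq \MO(-1)^{\oplus 2}$.
\end{prop}

\begin{proof}
Let $\mathcal H \subset \Hilb(X/S)$ be the part with Hilbert polynomial $t+1$ with respect to $L$. It is projective over $S$, and its closed points are the lines of $E$. Every point of $\mathcal H$ specialises to a closed point, so it corresponds to a smooth rational curve of degree one. By Corollary \ref{c-no-lines}, we get $\mathcal H_{\red} = E^{\vee}$.

For every line $\ell'$ we have $\chi(N_{\ell'/X})=2$. Proposition \ref{p-Hilb} shows that $\mathcal H$ is Cohen--Macaulay, with embedding dimension $2+h^0(N|_{\ell'})$ at $[\ell']$. By assumption, $\mathcal H$ is regular at $[\ell]$. It is therefore generically reduced, and hence reduced. So $\mathcal H = E^{\vee}$ has embedding dimension two everywhere, and $N(1)$ is trivial on every line.

The standard argument \cite[Chapter I, Theorem 3.2.1]{OSS80} now applies in any characteristic. Blow up a point of $E$, and consider the resulting ruling. The pullback of $N(1)$ is trivial on its fibres, so it comes from the base. It is also trivial on the exceptional section. Hence $N(1)$ is trivial.
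\end{proof}

\begin{prop}\label{p-ribbon}
If $a(\ell)=1$ for some line $\ell$, then $a(\ell')=1$ for every line $\ell'$.
\end{prop}

\begin{proof}
Let $J \subset E^{\vee}$ be the closed set of lines with $a=1$. Suppose that $\ell \in J \neq E^{\vee}$, so that $\dim J \leq 1$.

By a {\em ribbon} on a line $\ell'$, we mean the double structure on $\ell'$ in $X$ defined by a surjection $N^{\vee}_{\ell'/X} \to \MO_{\ell'}(-1)$. If $\ell' \notin J$, then Lemma \ref{l-types} shows that the only ribbon is the double line in $E$. If $\ell' \in J$, then the ribbons on $\ell'$ form a $\P^1$. Fix a ribbon $Y$ on $\ell$ which is not a subscheme of $E$.

We have $H^0(\MO_Y)=k$, so $Y$ is a subscheme of $F$. Since $H^1(T_{\ell}(-1))=0$, it is isomorphic to a double line in a plane. The bundle $N_{Y/X}$ has rank three and degree $\deg \omega_Y + \deg L|_Y = 0$. Hence $\chi(N_{Y/X})=3$. By Proposition \ref{p-Hilb}, the point $[Y]$ lies on an irreducible component $\mathcal H'$ of $\Hilb(X/S)$ of dimension at least three.

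The geometric members $Y'$ of $\mathcal H'$ near $[Y]$ are Cohen--Macaulay curves of degree two with $h^0(\MO_{Y'})=1$ and $h^1(\MO_{Y'})=0$, and they are not subschemes of $E$. In particular, their reduced irreducible components are smooth rational curves. If $\mathcal H'$ is horizontal, then its generic member is geometrically integral by Corollary \ref{c-no-lines}. This contradicts Remark \ref{r-horizontal}. If $\mathcal H'$ is vertical, then $Y'$ is supported on $E$ but is not a subscheme of $E$. So $Y'$ is non-reduced, and hence is a double structure on a line. As $\chi(\MO_{Y'})=1$, it is a ribbon, and its supporting line belongs to $J$. Therefore $\dim \mathcal H' \leq \dim J+1 \leq 2$, a contradiction.
\end{proof}

\subsection{Uniform bundles}

\begin{thm}\label{t-normal}
We have $N \simeq \MO(-1)^{\oplus 2}$.
\end{thm}

\begin{proof}
Suppose otherwise. By Propositions \ref{p-balanced} and \ref{p-ribbon}, the function $a(\ell)$ is a constant $a \in \{0,1\}$. Let $\Phi \subset E \times E^{\vee}$ be the incidence variety, with projections $\alpha : \Phi \to E$ and $\beta : \Phi \to E^{\vee}$. By cohomology and base change, $\beta^*\beta_*\alpha^*N(-a)$ is a line subbundle of $\alpha^*N(-a)$. Dualising, we obtain a surjection
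\begin{equation}\label{e-quot}
\alpha^*N^{\vee} \to \mathcal Q := \alpha^*\MO(-a) \otimes \beta^*\MO(b)
\end{equation}
for some integer $b$. Restriction to a fibre of $\alpha$ shows that $b \geq 0$.

Assume first that $b=0$. Then (\ref{e-quot}) descends to $E$, so $N$ is an extension of line bundles. Thus $N \simeq \MO(a) \oplus \MO(-2-a)$, and we have $h^0(N)>0$ and $h^1(N)=0$. By Proposition \ref{p-Hilb}, $\Hilb(X/S)$ has positive dimension at $[E]$. However, a two-dimensional subscheme of a fibre of $f$ lies over $\m$ and contains $E$. If it has the same Hilbert polynomial as $E$, then it equals $E$. So $[E]$ is an isolated point, a contradiction.

Assume now that $b>0$. The morphism $\Phi \to \Proj_E \Sym N^{\vee}$ defined by (\ref{e-quot}) is nonconstant on each fibre of $\alpha$, and hence surjective. As $a \geq 0$, we obtain
\[
h^0(E, \Sym^j N^{\vee}) \leq h^0(\Phi, \mathcal Q^j) \leq h^0(E^{\vee}, \MO(bj)) = O(j^2).
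\]
Let $I_E \subset \MO_X$ be the ideal of $E$, and set $J_j := H^0(X, I_E^j) \subset R$. Since $J_j/J_{j+1}$ embeds in $H^0(E, \Sym^j N^{\vee})$, the length of $R/J_j$ is $O(j^3)$.

Choose $c$ such that $I_E^c \subset \m\MO_X$. The module $\bigoplus_j H^0(X, \m^j\MO_X)$ is finite over $\bigoplus_j \m^j$ \cite[3.3.2]{EGA3}. Hence there is $j_0$ such that
\[
J_{cj} \subset H^0(X, \m^j\MO_X) \subset \m^{j-j_0} \qquad \text{for } j \geq j_0.
\]
It follows that the length of $R/\m^j$ is $O(j^3)$. This contradicts $\dim R=4$.
\end{proof}

\section{Results for fourfolds}

In Subsection \ref{ss-flip}, we construct the flip by the usual blowup and blowdown. In Subsection \ref{ss-ray}, we combine this with Keel's theorem to treat extremal rays.

\subsection{Flips}\label{ss-flip}

\begin{thm}\label{t-local-flip}
Theorem \ref{main-flip} holds in the situation of Notation \ref{n-local}.
\end{thm}

\setcounter{step}{0}
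\begin{proof}
Let $\sigma : Y \to X$ be the blowup along $E$, with exceptional divisor $G$. Set $H := \sigma^*\omega_X \otimes \MO_Y(-G)$. By Theorem \ref{t-normal},
\[
G \simeq \P^2_k \times \P^1_k, \qquad \MO_Y(-G)|_G \simeq \MO(1,1), \qquad H|_G \simeq \MO(0,1).
\]
The closed fibre of $Y \to \Spec R$ is supported on $G$, and $H^1(G, \MO(i,j))=0$ for $i,j \geq 0$. By the theorem on formal functions, all sections of $\MO_Y(-G)|_G$ and of $H|_G$ extend to $Y$.

\begin{step}\label{s1-flip}
We have $\Ex(f)=E$, and $F=E$ as schemes.
\end{step}

\begin{proof}[Proof of Step \ref{s1-flip}]
The sheaf $\MO_Y(-G)$ is ample on the closed fibre, and hence ample over $R$. It is trivial outside the closed fibre. So $Y \to \Spec R$ is finite, and therefore an isomorphism, over the punctured spectrum. Furthermore, $H^0(Y, \MO_Y(-G)) = \m$ surjects onto $H^0(G, \MO(1,1)) = H^0(E, I_E/I_E^2)$. Thus $\m\MO_X = I_E$ by Nakayama's lemma.
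\end{proof}

Lifts of a basis of $H^0(G, H|_G)$ generate $H$ and define a morphism $Y \to \P^1_R$. Let $\tau : Y \to X^+$ be the first map in its Stein factorisation. Then $H = \tau^*H^+$ for an ample invertible sheaf $H^+$. The restriction of $\tau$ to $G$ is the second projection onto a curve $\Gamma \simeq \P^1_k$, and $X^+ \to \Spec R$ is an isomorphism outside $\Gamma$. The sheaves $H^+$ and $\omega_{X^+}$ agree outside $\Gamma$, so they are isomorphic. Hence $X^+$ is the flip of $f$.

\begin{step}\label{s2-flip}
The scheme $X^+$ is regular.
\end{step}

\begin{proof}[Proof of Step \ref{s2-flip}]
We argue as in the proof of Castelnuovo's contraction theorem. Let $y \in \Gamma$ be a closed point, and let $\mathcal J \subset \MO_Y$ be the ideal of $\P^2_k \times \{y\}$. Then $\mathcal J/\mathcal J^2 \simeq \MO(1) \oplus \MO$, so $H^1(\mathcal J^j/\mathcal J^{j+1})=0$ for all $j$. By the theorem on formal functions, the ring $\widehat{\MO}_{X^+,y} = \varprojlim_j H^0(\MO_Y/\mathcal J^j)$ is complete for a filtration with associated graded ring
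\[
\bigoplus_{j \geq 0} H^0\big(\P^2_k, \Sym^j(\MO(1) \oplus \MO)\big).
\]
This is a polynomial ring in four variables of degree one. Hence lifts of these variables generate the maximal ideal, and the four-dimensional ring $\widehat{\MO}_{X^+,y}$ is regular.
\end{proof}

\begin{step}\label{s3-flip}
We have $N_{\Gamma/X^+} \simeq \MO(-1)^{\oplus 3}$, and $\tau$ is the blowup along $\Gamma$.
\end{step}

\begin{proof}[Proof of Step \ref{s3-flip}]
Take $s_0, s_1, s_2 \in H^0(X,L)$ restricting to a basis of $H^0(E, \MO(1))$, and regard them as sections of $\omega_{X^+}^{-1}$. Since $\tau^*\omega_{X^+}^{-1} = \sigma^*L \otimes \MO_Y(G)$, their pullbacks to $Y$ cut out $G$ as a scheme. At each closed point $y \in \Gamma$, their initial forms are therefore a basis of the subspace $H^0(\MO(1))$ of the graded ring in Step \ref{s2-flip}. So they are part of a regular system of parameters, and they cut out $\Gamma$. This gives
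\[
N_{\Gamma/X^+} \simeq (\omega_{X^+}^{-1}|_{\Gamma})^{\oplus 3} \simeq \MO(-1)^{\oplus 3}, \qquad I_{\Gamma}\MO_Y = \MO_Y(-G).
\]
The induced birational morphism from $Y$ to the blowup of $X^+$ along $\Gamma$ is finite, because $-G$ is ample. Its target is regular, so it is an isomorphism.
\end{proof}

This finishes the proof of the theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main-flip} and \ref{main-bpf}]
Let $z \in f(\Ex(f))$ be a closed point, and let $R$ be the completion of the strict henselisation of $\MO_{Z,z}$. By excellence, $\MO_{Z,z} \to R$ is a faithfully flat regular homomorphism. So $R$ is a normal domain and $X_R := X \times_Z \Spec R$ is regular. The scheme $X_R$ is connected because $H^0(\MO_{X_R})=R$. The residue field of $R$ is algebraically closed because $\kappa(z)$ is perfect. Thus $X_R \to \Spec R$ is as in Notation \ref{n-local}, and Theorem \ref{main-bpf} follows from Theorem \ref{t-bpf}.

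By Theorem \ref{t-local-flip}, every closed point of $f(\Ex(f))$ is isolated in it, so this set is finite. The fibre $F_z$, together with $L := \omega_X^{-1}$, becomes $(\P^2, \MO(1))$ over the algebraic closure of $\kappa(z)$. Hence the complete linear system of $L|_{F_z}$ gives $F_z \simeq \P^2_{\kappa(z)}$. The bundle $N_{F_z/X} \otimes L$ becomes trivial over the algebraic closure, so it is trivial. This proves (1).

Let $\sigma : Y \to X$ be the blowup of all these planes, with exceptional divisor $G$, and set $H := \sigma^*\omega_X \otimes \MO_Y(-G)$. By the local case, $H$ is generated over $Z$. Define
\[
X^+ := \Proj_Z \bigoplus_{j \geq 0} (f \circ \sigma)_*H^j.
\]
This construction commutes with flat base change, and over each $R$ it gives the scheme constructed in Theorem \ref{t-local-flip}. The assertions in (2) follow by faithfully flat descent. The flipped curves are identified with $\P^1_{\kappa(z)}$ by means of $\omega_{X^+}$, which has degree one on them.
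\end{proof}

\subsection{Extremal rays}\label{ss-ray}

\begin{proof}[Proof of Theorem \ref{main-ray}]
\setcounter{step}{0}
By Mori's cone theorem \cite{Mor82}, there is a nef Cartier divisor $H$ such that $H^{\perp} \cap \overline{NE}(X) = \mathcal R$ and $A := H-K_X$ is ample. Let $T$ be the union of the rational curves $\Gamma$ with $[\Gamma] \in \mathcal R$ and $-K_X \cdot \Gamma \leq 5$. These curves have bounded degree, and every component of a limit of them is again such a curve. So $T$ is closed. Since $\mathcal R$ is small, we have $\dim T \leq 2$.

\begin{step}\label{s1-ray}
Every subvariety $V \subset X$ with $r := \dim V>0$ and $H^r \cdot V=0$ is contained in $T$.
\end{step}

\begin{proof}[Proof of Step \ref{s1-ray}]
Let $j<r$ be the largest integer with $H^j \cdot A^{r-j} \cdot V>0$. The class $\gamma := H^j \cdot A^{r-j-1} \cdot V$ is a nonzero element of $\overline{NE}(X)$ with $H \cdot \gamma=0$. Hence $-K_X \cdot \gamma>0$. As $\epsilon>0$ tends to zero, the ray spanned by $(H+\epsilon A)^{r-1} \cdot V$ tends to the ray spanned by $\gamma$. Thus, for small rational $\epsilon$, a general complete intersection curve $C \subset V$ with respect to a multiple of $H+\epsilon A$ satisfies
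\[
8\, H \cdot C < -K_X \cdot C.
\]
By the theorem of Miyaoka--Mori \cite[Theorem II.5.8]{Kol96}, every point of $C$ lies on a rational curve $\Gamma$ with
\[
H \cdot \Gamma \leq 2 \dim X \cdot \frac{H \cdot C}{-K_X \cdot C} < 1.
\]
So $H \cdot \Gamma=0$. By bend-and-break \cite[Proposition 3.2]{Deb01}, we can arrange that $-K_X \cdot \Gamma \leq 5$ while keeping the given point on $\Gamma$. Hence $C \subset T$. Such curves $C$ are dense in $V$, and therefore $V \subset T$.
\end{proof}

\begin{step}\label{s2-ray}
The restriction $H|_T$ is numerically trivial.
\end{step}

\begin{proof}[Proof of Step \ref{s2-ray}]
Let $E$ be an irreducible component of $T$. Take one of the curves $\Gamma$ defining $T$ through a point of $E$ lying on no other component. It moves in a family of rational curves of dimension at least $-K_X \cdot \Gamma+1 \geq 2$. These curves lie in $T$, and hence in $E$. So $E$ is a surface. On a resolution of $E$, the proper transform of a general member has positive self-intersection and is orthogonal to the pullback of $H$. Since $H$ is nef, the Hodge index theorem gives $H|_E \equiv 0$.
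\end{proof}

By these two steps, $H$ is big, and $T$ is the union of the positive-dimensional subvarieties on which $H$ is not big. Keel's theorem \cite[Theorem 1.9]{Kee99} now gives two criteria. First, $H$ is semi-ample if $H|_T$ is. Second, $H$ is endowed with a map if $H|_T$ is, where being endowed with a map means that some proper morphism to an algebraic space contracts exactly the subvarieties on which the divisor is not big.

By Step \ref{s2-ray}, $H|_T$ is endowed with the map to a point. After Stein factorisation, we obtain a birational morphism $f : X \to Z$ to a normal algebraic space which contracts exactly the curves in $\mathcal R$. We have $\Ex(f)=T$, and $-K_X = A-H$ is $f$-ample. Applying Theorem \ref{main-flip} over affine \'etale charts of $Z$, we see that $T$ is a disjoint union of planes with normal bundle $\MO(-1)^{\oplus 2}$. In particular, $H|_T$ is trivial. So $H$ is semi-ample and $Z$ is projective. By Theorem \ref{main-flip} again, the flip $X^+$ is a smooth projective fourfold.

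Let $m$ be the number of planes, and let $Y$ be the common blowup. The blowup formula in \'etale cohomology gives
\[
b_4(X)+m = b_4(Y) = b_4(X^+)+2m.
\]
Thus each flip decreases the positive integer $b_4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main-cor}]
If $K_X$ is not nef, then there is a $K_X$-negative extremal ray. Its curves lie in the base locus of $|mK_X|$, so the ray is small and Theorem \ref{main-ray} applies. The flip is an isomorphism in codimension one, so $X^+$ again satisfies the hypothesis. After fewer than $b_4(X)$ flips, the canonical divisor is nef.
\end{proof}

\end{document}
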